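# Invariant ccc ideals on Borel groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study standard Borel groups that carry a left invariant σ-ideal satisfying the countable chain condition. We prove that a standard Borel group is Polishable if and only if it carries such an ideal that is Borel on Borel. Neither commutativity nor a Fubini property is assumed. We also show that a Borel subgroup of a Polish group is Polishable if and only if its coset relation is Borel reducible to an idealistic relation, or to an orbit equivalence relation.

## 1. Introduction

A theorem of Weil and Mackey recovers the topology of a locally compact group from its null sets. This paper is concerned with the corresponding problem for arbitrary Polish groups, which goes back to Kechris and Louveau [KeLo]: must a Borel group with a definable invariant ccc ideal be a Polish group?

We begin with the definitions. Our reference for descriptive set theory is [Ke].

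A *Borel group* is a group $H$ with a standard Borel structure in which multiplication and inversion are Borel. It is *Polishable* if some Polish group topology on $H$ generates its Borel sets. By an *ideal* on a standard Borel space $Z$ we mean a σ-ideal $I$ of Borel sets with $Z\notin I$. Sets in $I$ are *null* and the other Borel sets are *positive*. An ideal is

1. *ccc* if there is no uncountable family of positive sets with pairwise null intersections;
2. *Borel* (or Borel on Borel) if $\{y:A_y\in I\}$ is Borel for every standard Borel $Y$ and every Borel $A\subseteq Y\times Z$;
3. *left invariant*, when $Z$ is a Borel group, if left translates of null sets are null.

Consider four classes of Borel groups.

- **LC**: the groups whose Borel sets come from a locally compact Polish group topology.
- **PG**: the Polishable groups.
- **MG**: the groups with a Borel probability measure whose null ideal is left invariant.
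- **IG**: the groups with a left invariant Borel ccc ideal.

Haar measure and the meager ideal give the vertical inclusions in the diagram
$$
\begin{array}{ccc}
\mathbf{MG}&\subset&\mathbf{IG}\\
\cup&&\cup\\
\mathbf{LC}&\subset&\mathbf{PG}.
\end{array}
$$
The problem is whether **IG** = **PG**.

For a Borel subgroup $H$ of a Polish group $G$, let $E_H$ be the relation $xy^{-1}\in H$ on $G$. Let $E_1$ be eventual equality of sequences of reals. The following known results are the background.

**Theorem 1.1.** *(i) (Weil [We], Mackey [Ma])* **MG** = **LC**.

*(ii) (Kechris and Louveau [KeLo]) If $H$ is a Polishable subgroup of $G$, then $E_1$ is not Borel reducible to $E_H$.*

*(iii) (Solecki [So2]) The converse of (ii) holds if $H$ is abelian, or is the union of an increasing sequence of Polishable subgroups.*

To our knowledge, Polishability has so far been derived from an invariant ideal only under further hypotheses, namely a Fubini property of the ideal or commutativity of the group; see [KeLo], [So1] and [So2]. Measure and category have the Fubini property, but a ccc ideal need not, and there are invariant ccc ideals of quite different kinds [RoSh], [Ta].

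We prove in Theorem 5.1 that **IG** = **PG**. In Theorem 6.1 we characterize Polishable subgroups by their coset relations, with no algebraic restriction on the subgroup.

The plan of the proof comes from the metrization theorem of Balcar, Główczyński and Jech [BaGlJe] for complete Boolean algebras. They start with a topology in which the operations are only separately continuous. Their key lemma (4.11) passes to limits of sequences to find, for each neighborhood $U$, a neighborhood $V$ with $V\vee V\vee V\subseteq U\vee U$. The chain condition then yields countably many neighborhoods that separate points (their Lemma 5.8), and a metric follows. Our Theorem 4.5 and Lemma 5.3 are the counterparts of these two steps. Their limits are the upper limits available in a complete algebra. A Borel group has no limits to begin with, and we construct them in Section 4.

## 2. Ideals and actions

A *Borel field of ideals* on $W$, indexed by a standard Borel space $X$, is a family $J=\{J_x:x\in X\}$ of ideals such that $\{(x,y):A_y\in J_x\}$ is Borel for every standard Borel $Y$ and every Borel $A\subseteq Y\times W$. If $I$ is an ideal on $X$, we define an ideal on $X\times W$ by
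$$A\in I\otimes J\iff\{x:A_x\notin J_x\}\in I.$$
It is Borel when $I$ is. A single Borel ideal is regarded as a constant field.

For a Borel ideal $I$ on $Z$ let $I^1=I$ and $I^{m+1}=I\otimes I^m$. Null and positive subsets of $Z^m$ are understood with respect to $I^m$. By induction on $m$, a rectangle $A\times B\subseteq Z^m\times Z^l$ is positive if and only if both $A$ and $B$ are.

Call an ideal on $W$ *weakly ccc* if no Borel set $A\subseteq Y\times W$ has uncountably many positive sections $A_y$ with pairwise null intersections. To see that products are weakly ccc we use absoluteness, as in the theory of Souslin forcing [JuSh].

**Lemma 2.1.** *Let $S\subseteq X\times Y\times Y$ be Borel. Suppose that in some generic extension there are $x\in X$ and an uncountable $T\subseteq Y$ with $(x,y,y')\in S$ for all distinct $y,y'\in T$. Then such $x$ and $T$ exist in the ground model.*

*Proof.* We may assume that $X=Y=2^\omega$. Represent the digits of $x$ by propositional symbols and the digits of the members of $T$ by unary predicates. The statement then says that a certain sentence of $L_{\omega_1\omega}(Q)$ has a model, where $Q$ is the quantifier "for uncountably many". By Keisler's completeness theorem [Kei], a sentence of this logic with no model has a formal refutation. A refutation in the ground model remains one in the extension. ∎

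**Lemma 2.2.** *If $I$ is a ccc ideal on $X$ and $J$ is a Borel field of weakly ccc ideals on $W$, then $I\otimes J$ is weakly ccc.*

*Proof.* Suppose that a Borel set $A\subseteq Y\times X\times W$ and points $y_\alpha$, $\alpha<\omega_1$, form a counterexample. Let $S$ be the Borel set of all $(x,y,y')$ such that
$$A_{y,x}\notin J_x,\qquad A_{y',x}\notin J_x,\qquad A_{y,x}\cap A_{y',x}\in J_x.$$
The sets $P_\alpha=\{x:A_{y_\alpha,x}\notin J_x\}$ are $I$-positive. For $\alpha\ne\beta$ we have $(x,y_\alpha,y_\beta)\in S$ for all $x\in P_\alpha\cap P_\beta$ outside a null set.

Forcing with the $I$-positive sets adds a point $x$ that lies in a ground model Borel set exactly when that set is in the generic filter ([Za], Section 2.1). By ccc, some condition forces $x\in P_\alpha$ for uncountably many $\alpha$. Thus Lemma 2.1 applies to $S$, and some $J_x$ in the ground model is not weakly ccc. ∎

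**Definition 2.3.** A *ccc action* of a Borel group $H$ is a free Borel action of $H$ on a standard Borel space $Z$, together with an invariant Borel ideal $I$ on $Z$, such that for every $m\geq 1$:

(i) $I^m$ is weakly ccc;

(ii) there is a Borel map $\eta_m$ from $Z^m$ to a Polish space such that $\eta_m(a)=\eta_m(b)$ if and only if $b=ga$ for some $g\in H$.

Here $H$ acts on $Z^m$ diagonally. This action preserves $I^m$.

**Example 2.4.** Let $I$ be a left invariant Borel ccc ideal on $H$. The action of $H$ on itself by left translations is a ccc action. Condition (i) follows from Lemma 2.2 by induction, and for (ii) we take $\eta_m(a)=(a_1^{-1}a_1,\dots,a_1^{-1}a_m)$.

A second example appears in Section 6.

## 3. Neighborhoods

In Sections 3 and 4 we fix a ccc action of $H$ on $Z$. For Borel sets $A,B\subseteq Z^m$ let
$$O(A,B)=\{g\in H: gA\cap B\text{ is positive}\}.$$
This set is Borel because $I^m$ is. As in Weil's construction, we put $N(A)=O(A,A)$ for positive $A$. Let $\mathcal N$ be the family of all the sets $N(A)$, for all $m$. For $V\subseteq H$ we write $V^k$ for the set of products of $k$ elements of $V$.

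**Proposition 3.1.** *(i) Each $V\in\mathcal N$ is symmetric and contains $1$.*

*(ii) $\mathcal N$ is closed under conjugation and under finite intersections.*

*(iii) For each $V\in\mathcal N$, countably many left translates of $V$ cover $H$.*

*(iv) If $g\in O(A,B)$ then $Vg\subseteq O(A,B)$ for some $V\in\mathcal N$.*

*Proof.* Part (i) follows from invariance. For (ii) note that $gN(A)g^{-1}=N(gA)$ and $N(A)\cap N(B)=N(A\times B)$.

(iii) Let $V=N(A)$. Let $T\subseteq H$ be maximal such that $tA\cap t'A$ is null for distinct $t,t'\in T$. By 2.3(i), $T$ is countable, and by maximality $H=TV$.

(iv) Let $C=gA\cap B$ and $V=N(C)$. If $h\in V$, then $hgA\cap B$ includes the positive set $hC\cap C$. ∎

So the sets $O(A,B)$ form a base for a topology on $H$ in which multiplication is separately continuous.

**Definition 3.2.** A *condition* is a pair $p=(A,B)$ of Borel subsets of some $Z^m$, $m\geq1$, such that $O(p)=O(A,B)$ is nonempty. A condition $q=(A',B')$ *extends* $p$ if some coordinate projection $\pi$ maps $A'$ into $A$ and $B'$ into $B$.

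Two operations on conditions will be needed. First, if $p=(A,B)$ and $q=(A',B')$ satisfy $O(p)\cap O(q)\ne\emptyset$, then
$$(A\times A',\,B\times B')$$
is a condition extending both. Second, for $g,h\in H$ let
$$gph^{-1}=(hA,gB).$$
This is a condition, and $O(gph^{-1})=gO(p)h^{-1}$.

For a tuple $\bar p=(p_1,\dots,p_k)$ of conditions let $O(\bar p)=O(p_1)\cdots O(p_k)$. Tuples are extended term by term.

**Lemma 3.3.** *If $\bar p$ has length $k$ and $g\in O(\bar p)$, then $V^kg\subseteq O(\bar p)$ for some $V\in\mathcal N$.*

*Proof.* Write $g=g_1\cdots g_k$ with $g_i\in O(p_i)$, and choose $V_i\in\mathcal N$ with $V_ig_i\subseteq O(p_i)$. Let $c_i=g_1\cdots g_{i-1}$ and $V=\bigcap_i c_iV_ic_i^{-1}$. For $v_1,\dots,v_k\in V$ we have
$$v_1\cdots v_k\,g=(c_1^{-1}v_1c_1\,g_1)\cdots(c_k^{-1}v_kc_k\,g_k),$$
and the $i$th factor is in $V_ig_i$. ∎

## 4. Continuity of multiplication

We now assign limits to descending sequences of conditions.

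Fix any Polish topology on $Z$ that generates its Borel sets. For each nonempty Borel $A\subseteq Z^m$ fix a complete separable metric $d_A$ on $A$, generating its Borel subsets, such that $\eta_m\restriction A$ and the inclusion $A\to Z^m$ are continuous ([Ke], 13.1 and 13.11).

A *thread* is a sequence $(p_0,\pi_0,p_1,\pi_1,\dots)$, where $p_n=(A_n,B_n)$ are conditions and the projection $\pi_n$ witnesses that $p_{n+1}$ extends $p_n$. For $l\ge n$ let $A_{n,l}\subseteq A_n$ and $B_{n,l}\subseteq B_n$ be the images of $A_l$ and $B_l$ under the composed projections. The thread is *fine* if for every $n$ the $d_{A_n}$-diameter of $A_{n,l}$ and the $d_{B_n}$-diameter of $B_{n,l}$ tend to $0$ as $l\to\infty$.

**Lemma 4.1.** *Let a finite initial part of a thread end with $p_l$, and let $g\in O(p_l)$ and $\varepsilon>0$. We can add a term $p_{l+1}$ so that $g\in O(p_{l+1})$ and all $A_{n,l+1}$ and $B_{n,l+1}$ with $n\le l$ have diameter less than $\varepsilon$.*

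*Proof.* Split $A_l$ and $B_l$ into countably many Borel pieces whose images at the levels $n\le l$ have diameter less than $\varepsilon$. Since $gA_l\cap B_l$ is positive, so is $gA'\cap B'$ for some pieces $A'$ and $B'$. Let $p_{l+1}=(A',B')$ and let $\pi_l$ be the identity. ∎

Let $T(p)$ be the set of threads with $p_0=p$, with basic open sets given by finite initial parts. This is a completely metrizable space, in general not separable. By Lemma 4.1 the fine threads form a dense $G_\delta$ subset.

**Lemma 4.2.** *Let $t$ be a fine thread. For each $n$, the sets $\bigcap_lA_{n,l}$ and $\bigcap_lB_{n,l}$ are singletons $\{a^n\}$ and $\{b^n\}$. There is a unique $L(t)\in H$ such that $b^n=L(t)a^n$ for all $n$.*

*Proof.* By completeness the decreasing sets $A_{n,l}$ converge to a point $a^n\in A_n$. They also converge to it in the product topology, so $\pi_n(a^{n+1})=a^n$. Hence $a^n\in A_{n,l}$ for all $l$, and it is the only such point. The points $b^n$ are obtained in the same way.

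Fix $n$, with $A_n\subseteq Z^m$. For $l\ge n$ take any $g_l\in O(p_l)$. As $g_lA_l$ meets $B_l$, there is $x_l\in A_{n,l}$ with $g_lx_l\in B_{n,l}$. Then
$$x_l\to a^n\ \text{ in } d_{A_n},\qquad g_lx_l\to b^n\ \text{ in } d_{B_n}.\tag{1}$$
Since $\eta_m(x_l)=\eta_m(g_lx_l)$, continuity gives $\eta_m(a^n)=\eta_m(b^n)$. So $b^n=ga^n$ for some $g\in H$. Projecting, we get $b^0=ga^0$. The action is free, so $g$ is unique and does not depend on $n$. ∎

In particular, every tail of a fine thread is fine and has the same limit $L$.

The pair $(a^0,b^0)$ depends continuously on the fine thread $t\in T(p)$. The element $L(t)$ is a Borel function of this pair, because the function has a Borel graph ([Ke], 14.12). Therefore, for every Borel $X\subseteq H$, the set
$$\{(t_1,\dots,t_k):\text{all }t_i\text{ are fine and }L(t_1)\cdots L(t_k)\in X\}$$
has the Baire property in $T(p_1)\times\dots\times T(p_k)$. If it is comeager, we say that $\bar p$ *forces* $X$.

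**Lemma 4.3.** *(i) No tuple forces two disjoint sets.*

*(ii) If $\bar p$ forces $X$, so does every extension of $\bar p$.*

*(iii) If Borel sets $X_n$, $n\in\omega$, cover $H$, then every tuple has an extension that forces some $X_n$.*

*(iv) If $\bar p$ forces $X$ and $h_0,\dots,h_k\in H$, then $(h_0p_1h_1^{-1},\dots,h_{k-1}p_kh_k^{-1})$ forces $h_0Xh_k^{-1}$.*

*Proof.* Part (i) is the Baire category theorem.

Consider a basic open subset of $T(p)$ given by an initial part ending with $q$. Passing to tails maps it homeomorphically onto $T(q)$ and preserves $L$ on a comeager set. This gives (ii). It also gives (iii), since a nonmeager set with the Baire property is comeager in a basic open set.

(iv) Applying $q\mapsto gqh^{-1}$ to every term is a homeomorphism $t\mapsto t'$ of $T(p)$ onto $T(gph^{-1})$. For comeager many $t$, both $t$ and $t'$ are fine. In that case the singletons of Lemma 4.2 for $t'$ are $\{ha^n\}$ and $\{gb^n\}$, so $L(t')=gL(t)h^{-1}$. In the product of the limits, $h_1,\dots,h_{k-1}$ cancel. ∎

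The next lemma connects the sets $O(\bar p)$ with the sets that $\bar p$ forces. It takes the place of a Fubini theorem.

**Lemma 4.4.** *Let $\bar p$ and $\bar q$ have the same length, and let them force $X$ and $X'$ respectively. If $h\in H$ and $hO(\bar p)$ meets $O(\bar q)$, then $hX$ meets $X'$.*

*Proof.* Let $hx_1\cdots x_k=y_1\cdots y_k$ with $x_i\in O(p_i)$ and $y_i\in O(q_i)$. Put
$$h_i=(y_1\cdots y_i)^{-1}\,h\,x_1\cdots x_i\qquad(0\le i\le k).$$
Then $h_0=h$, $h_k=1$ and $y_i=h_{i-1}x_ih_i^{-1}$. By Lemma 4.3(iv), the conditions $p_i'=h_{i-1}p_ih_i^{-1}$ form a tuple that forces $hX$. As $y_i\in O(p'_i)\cap O(q_i)$, the conditions $p_i'$ and $q_i$ have a common extension $r_i$. The tuple $\bar r$ forces both $hX$ and $X'$, so these sets meet. ∎

**Theorem 4.5.** *For every $U\in\mathcal N$ and every $k\geq 1$ there is a $V\in\mathcal N$ such that $V^k\subseteq U^2$.*

*Proof.* By 3.1(iii) and 4.3(iii), some tuple of length $k$ forces a left translate of $U$. By 4.3(iv), some tuple $\bar p$ of length $k$ forces $U$. Take $g\in O(\bar p)$, and by Lemma 3.3 take $V\in\mathcal N$ with $V^kg\subseteq O(\bar p)$.

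If $h\in V^k$ then $hg\in hO(\bar p)\cap O(\bar p)$. By Lemma 4.4, $hU$ meets $U$. Hence $h\in UU^{-1}=U^2$. ∎

## 5. Metrizability

**Theorem 5.1.** *For a Borel group $H$ the following are equivalent:*

*(i) $H$ is Polishable,*

*(ii) $H$ carries a left invariant Borel ccc ideal.*

The meager ideal of a Polish group is invariant and ccc, and it is Borel by the Montgomery–Novikov theorem ([Ke], 16.1). So (i) implies (ii). For the converse we first embed $H$ in a Polish group (5.2–5.4), and then show that it is a Polishable subgroup (5.5–5.6).

**Lemma 5.2.** *Let a ccc action of $H$ be given. Let $\mathcal V\subseteq\mathcal N$ be countable with $\bigcap\{V^2:V\in\mathcal V\}=\{1\}$, and let $\sigma:H^{<\omega}\to\mathcal N$ be any function. There are a metrizable group topology $\tau$ on $H$ and a countable $\tau$-dense subgroup $D$ such that*

*(i) every $\tau$-open set is Borel,*

*(ii) $V^2$ is a $\tau$-neighborhood of $1$ whenever $V\in\mathcal V$ or $V=\sigma(s)$ with $s\in D^{<\omega}$.*

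*Proof.* Closing off in $\omega$ steps, and using Proposition 3.1 and Theorem 4.5, we find a countable subgroup $D$ and a countable family $\mathcal N_0\subseteq\mathcal N$ with these properties:

- $\mathcal N_0$ includes $\mathcal V$ and contains $\sigma(s)$ for all $s\in D^{<\omega}$;
- $\mathcal N_0$ is closed under finite intersections and under conjugation by elements of $D$;
- for each $U\in\mathcal N_0$ we have $H=DU=UD$, and $W^4\subseteq U^2$ for some $W\in\mathcal N_0$.

We claim that $\{U^2:U\in\mathcal N_0\}$ is a neighborhood base at $1$ of a group topology $\tau$. Only conjugation by an arbitrary $h\in H$ needs checking. Given $U$, choose $W\in\mathcal N_0$ with $W^4\subseteq U^2$, and write $h=wd$ with $w\in W$ and $d\in D$. For $V=d^{-1}Wd$ we get $hV^2h^{-1}=wW^2w^{-1}\subseteq U^2$.

The topology is Hausdorff and first countable, hence metrizable by the Birkhoff–Kakutani theorem.

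Let $P$ be open and $h\in P$. Choose $U\in\mathcal N_0$ with $hU^2\subseteq P$, and $d\in D$ with $h\in dU$. Then $d\in dU\subseteq hU^2\subseteq P$. So $D$ is dense, and $P$ is a union of countably many Borel sets $dU$. ∎

We shall use the standard fact that the two-sided completion of a separable metrizable group is a Polish group, and that continuous homomorphisms into Polish groups extend to it ([Ga], Chapter 2).

**Lemma 5.3.** *Let $I$ be a left invariant Borel ccc ideal on $H$, and consider the action in Example 2.4. There is a countable $\mathcal V\subseteq\mathcal N$ with $\bigcap\{V^2:V\in\mathcal V\}=\{1\}$.*

*Proof.* Fix a separable metric on $H$ that generates its Borel sets. Call a pair $(V,g)\in\mathcal N\times H$ *$n$-good* if $V^3g\subseteq O(\bar q)$ for some triple $\bar q$ that forces a set of diameter at most $2^{-n}$.

Let $\mathcal M_n$ be a maximal family of $n$-good pairs for which the sets $Vg$ are pairwise disjoint. Each $Vg=g(g^{-1}Vg)$ is $I$-positive, by 3.1(ii), 3.1(iii) and left invariance. So $\mathcal M_n$ is countable by ccc. Let $\mathcal V$ consist of all $V$ that occur in some $\mathcal M_n$.

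Let $h\ne1$. The group is covered by countably many sets $P\cap h^{-1}P'$, where $P$ and $P'$ are basic open sets at positive distance. By Lemma 4.3(iii) there are a triple $\bar p$, a Borel set $X$ and an $n$ such that $\bar p$ forces $X$ and
$$\operatorname{dist}(X,hX)>2^{-n}.$$
After extending $\bar p$, we may assume that it also forces a set of diameter at most $2^{-n}$. By Lemma 3.3, $O(\bar p)$ includes $V'g'$ for some $n$-good pair $(V',g')$. By maximality there are $(V,g)\in\mathcal M_n$ and a point $z\in O(\bar p)\cap Vg$.

Let $\bar q$ witness that $(V,g)$ is $n$-good, forcing a set $X'$ of diameter at most $2^{-n}$. If $h\in V^2$, then both $z$ and $hz$ lie in $V^3g\subseteq O(\bar q)$. By Lemma 4.4, $X'$ would meet both $X$ and $hX$, which is impossible. Thus $h\notin V^2$. ∎

**Corollary 5.4.** *A Borel group with a left invariant Borel ccc ideal is isomorphic, as a Borel group, to a Borel subgroup of a Polish group.*

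*Proof.* Let $\tau$ be given by Lemmas 5.3 and 5.2, with any $\sigma$. The inclusion of $H$ in the completion of $(H,\tau)$ is an injective Borel homomorphism. By the Lusin–Souslin theorem ([Ke], 15.1) it is a Borel isomorphism onto a Borel set. ∎

In 5.5 and 5.6 we assume:

($*$) $H$ is a Borel subgroup of a Polish group $G$, a ccc action of $H$ on $Z$ is given, and there is a Borel map $\xi:Z\to G$ with $\xi(hz)=h\xi(z)$ for all $h\in H$ and $z\in Z$.

**Lemma 5.5.** *There is a function $\sigma:H^{<\omega}\to\mathcal N$ such that every sequence satisfying*
$$g_0=1,\qquad g_{n+1}\in\sigma(g_0,\dots,g_n)^2\,g_n\tag{2}$$
*converges in $G$ to an element of $H$.*

*Proof.* Choose the topology of $Z$ in Section 4 so that $\xi$ is continuous. Let $t$ be a fine thread with terms $p_l$, and let $u_l\in O(p_l)$. We claim that $u_l\to L(t)$ in $G$. Taking first coordinates in (1), we obtain points of $Z$ with $z_l\to a$ and $u_lz_l\to L(t)a$. Therefore
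$$u_l=\xi(u_lz_l)\,\xi(z_l)^{-1}\longrightarrow\xi(L(t)a)\,\xi(a)^{-1}=L(t).$$

We define $\sigma$ by recursion on the finite sequences that satisfy (2); elsewhere it is arbitrary. To $(g_0,\dots,g_n)$ we attach initial parts of two threads, ending with $p_n$ and $q_n$, and a factorization $g_n=x_ny_n$ with $x_n\in O(p_n)$ and $y_n\in O(q_n)$. We start with $p_0=q_0=(Z,Z)$ and $x_0=y_0=1$.

By Lemma 3.3, choose $V=\sigma(g_0,\dots,g_n)$ so that $V^2g_n\subseteq O(p_n)O(q_n)$. Any $g_{n+1}\in V^2g_n$ factors as $x_{n+1}y_{n+1}$ with $x_{n+1}\in O(p_n)$ and $y_{n+1}\in O(q_n)$. Extend the two threads by Lemma 4.1, applied to these two elements with $\varepsilon=2^{-n}$.

An infinite sequence satisfying (2) produces two fine threads $t$ and $t'$. By the claim, $g_n=x_ny_n\to L(t)L(t')\in H$. ∎

**Proposition 5.6.** *Under ($*$), $H$ is Polishable.*

*Proof.* Let $P$ be an open neighborhood of $1$ in $G$. Countably many right translates of $P$ cover $G$, so $A=\xi^{-1}(Px)$ is positive for some $x$. Then $N(A)\subseteq PP^{-1}$. Hence there is a countable $\mathcal V\subseteq\mathcal N$ such that every neighborhood of $1$ in $G$ includes $V^2$ for some $V\in\mathcal V$.

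Apply Lemma 5.2 to $\mathcal V$ and the function $\sigma$ of Lemma 5.5. Let $\hat H$ be the completion of $(H,\tau)$. The inclusion of $H$ in $G$ extends to a continuous homomorphism $j:\hat H\to G$. We shall show that the Borel subgroup $K=j^{-1}(H)$ is nonmeager in $\hat H$.

Let $s=(g_0,\dots,g_n)$ be a sequence in $D$ that satisfies (2). By 5.2(ii) there is an open neighborhood $W_s$ of $g_n$ in $\hat H$ with $W_s\cap H\subseteq\sigma(s)^2g_n$. So for every $d\in D\cap W_s$, the sequence $s^\frown d$ again satisfies (2).

Here is a strategy for the second player in the Banach–Mazur game on $W_{(1)}$. She keeps a sequence $s$ as above, initially $(1)$. When her opponent plays a nonempty open $P\subseteq W_s$ in round $n$, she picks $d\in D\cap P$. She answers with an open neighborhood of $d$ inside $P\cap W_{s^\frown d}$ of diameter less than $2^{-n}$, and replaces $s$ by $s^\frown d$.

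A point $x$ that lies in all the sets played is the limit in $\hat H$ of a sequence satisfying (2). Then $j(x)$ is the limit of this sequence in $G$, and $j(x)\in H$ by Lemma 5.5. Hence $K$ is comeager in $W_{(1)}$ ([Ke], 8.33).

By Pettis's theorem ([Ke], 9.9), $K$ is open, and therefore closed. It includes the dense set $H$, so $K=\hat H$. Thus $j$ induces a continuous bijective homomorphism of the Polish group $\hat H/\ker j$ onto $H$. By the Lusin–Souslin theorem this is a Borel isomorphism. ∎

*Proof of Theorem 5.1.* Assume (ii). By Corollary 5.4 we may regard $H$ as a Borel subgroup of a Polish group $G$. Then ($*$) holds for the action in Example 2.4, with $\xi$ the inclusion. Apply Proposition 5.6. ∎

Together with the theorem of [BaGlJe], this gives a form of the Mackey–Weil theorem that mentions neither a measure nor definability.

**Corollary 5.7.** *A Borel group $H$ belongs to* **LC** *if and only if it carries a left invariant ccc ideal $I$ such that the sequential topology on the algebra $\operatorname{Borel}(H)/I$ is Hausdorff.*

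*Proof.* By Theorem 5.1 of [BaGlJe], the sequential topology on a complete ccc Boolean algebra is Hausdorff exactly when the algebra carries a strictly positive continuous submeasure. So for $H$ in **LC** we may take the Haar null ideal.

Conversely, let $\mu$ be a continuous submeasure on the Borel sets whose null ideal is $I$. For Borel $A\subseteq Y\times H$, the function $y\mapsto\mu(A_y)$ is Borel. Indeed, this holds for finite unions of rectangles and is preserved by monotone limits. Thus $I$ is Borel, and $H$ is Polishable by Theorem 5.1.

Fix a complete metric for the Polish topology. For each $n\geq0$, continuity of $\mu$ gives a finite union $F_n$ of closed balls of radius $2^{-n}$ with $\mu(H\setminus F_n)<2^{-n-2}\mu(H)$. The set $C=\bigcap_nF_n$ is compact and positive. Since $N(C)\subseteq CC^{-1}$, countably many translates of the compact set $CC^{-1}$ cover $H$. By the Baire category theorem it has nonempty interior. ∎

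## 6. Coset equivalence relations

An *orbit equivalence relation* is one induced by a Borel action of a Polish group. A Borel equivalence relation $F$ on a Polish space $X$ is *idealistic* if there is a Borel field $\{I_x:x\in X\}$ of ccc ideals on $X$ such that $I_x$ depends only on the class $[x]_F$ and contains its complement. (Our notion of a Borel field allows parameters.)

A general question in this area is whether every idealistic relation is Borel reducible to an orbit equivalence relation; see [KeLo] and [HjKe]. For coset relations both properties turn out to be equivalent to Polishability.

**Theorem 6.1.** *For a Borel subgroup $H$ of a Polish group $G$ the following are equivalent:*

*(i) $H$ is Polishable,*

*(ii) $E_H$ is idealistic,*

*(iii) $E_H$ is Borel reducible to an idealistic relation,*

*(iv) $E_H$ is Borel reducible to an orbit equivalence relation.*

*Proof.* If $H$ is Polishable, then $E_H$ is induced by the action of $H$ on $G$ by left translations, and so (iv) holds. The ideals
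$$I_x=\{A:\{h\in H:hx\in A\}\text{ is meager in }H\}$$
witness (ii), by [Ke], 16.1. Clearly (ii) implies (iii).

*(iii) implies (i).* Let $f:G\to X$ be a Borel reduction of $E_H$ to an idealistic relation $F$, and let $J_x=I_{f(x)}$. Put
$$Z=\{(x,c)\in G\times X: f(x)\mathrel Fc\},\qquad h(x,c)=(hx,c),\qquad \xi(x,c)=x.$$
This is a free Borel action of $H$, and $\xi$ is equivariant.

Let $\mathcal M$ be the meager ideal of $G$. The complement of $Z$ belongs to $\mathcal M\otimes J$. Let $I$ be the restriction of $\mathcal M\otimes J$ to $Z$. It is a Borel ideal, and it is invariant because $J_{hx}=J_x$ for $h\in H$.

By Lemma 2.2, $I$ is weakly ccc. The ideal $I^{m+1}$ is the restriction to $Z^{m+1}$ of the product of $\mathcal M$ with the Borel field $\{J_x\otimes I^m:x\in G\}$. So if $I^m$ is weakly ccc, two applications of Lemma 2.2 show that $I^{m+1}$ is too. Finally let
$$\eta_m\big((x_1,c_1),\dots,(x_m,c_m)\big)=(c_1,\dots,c_m,\;x_1^{-1}x_2,\dots,x_1^{-1}x_m).$$
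This map is constant on orbits. If two tuples have the same value, then $f(x_1)\mathrel Ff(x_1')$, so $x_1'=hx_1$ for some $h\in H$. It follows that $x_i'=hx_i$ for all $i$. Thus ($*$) holds, and Proposition 5.6 applies.

*(iv) implies (i).* Let $f$ be a Borel reduction of $E_H$ to the orbit relation of a Borel action of a Polish group $\Gamma$. By the Jankov–von Neumann theorem ([Ke], 18.1), there is a $\sigma(\boldsymbol\Sigma^1_1)$-measurable map $s$ from the saturation of $f(G)$ to $G$ such that $f(s(c))$ lies in the orbit of $c$. Define $\rho:G\times\Gamma\to H$ by
$$\rho(x,\gamma)=x\cdot s(\gamma f(x))^{-1}.$$
The map $\rho$ is Baire measurable, so it agrees with a Borel map on a comeager set. Hence the Borel sets $A\subseteq H$ with $\rho^{-1}(A)$ meager form a Borel ccc ideal.

Given $h\in H$ and $x\in G$, choose $\delta\in\Gamma$ with $f(hx)=\delta f(x)$. Then $\rho(hx,\gamma\delta^{-1})=h\rho(x,\gamma)$ for all $\gamma$. So the section of $\rho^{-1}(hA)$ at $hx$ is a right translate of the section of $\rho^{-1}(A)$ at $x$. By the Kuratowski–Ulam theorem the ideal is left invariant. By Theorem 5.1, $H$ is Polishable. ∎

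We do not decide whether $E_1$ is Borel reducible to $E_H$ for every non-Polishable Borel subgroup $H$. By Theorem 6.1, this is exactly the case of coset relations in the conjecture of [HjKe] that every Borel equivalence relation either reduces to an orbit equivalence relation or has $E_1$ reducible to it.
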